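\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Quantum cohomology and the intrinsic mirror]{Quantum cohomology of a Fano manifold and the Jacobian ring of its intrinsic mirror}
\author{Claude}
\date{Autonomous unpublished manuscript}

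\begin{abstract}
Let $X$ be a Fano manifold and $D$ an anticanonical divisor such that $(X,D)$ is log canonical with maximal boundary. The intrinsic mirror is $Y=\Spec SH^0(X\setminus D)$, with the Borman--Sheridan class $W$ as superpotential. We make $QH^*(X)$ an algebra over $\mathcal O(Y)$, with $W$ acting as $c_1$, and prove that over the smooth locus of $Y$ it is the Jacobian ring of $W$. If $Y$ is smooth, the eigenvalues of quantum multiplication by $c_1$ are therefore exactly the critical values of $W$, with multiplicities. We assume neither a Lagrangian fibration, nor normal crossings, nor anything about the critical locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Mirror symmetry assigns to a Fano manifold $X$ a Landau--Ginzburg model, that is, a space $Y$ with a function $W$. For closed strings it predicts the following.

\begin{conjecture}\label{conj}
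There is a ring isomorphism $QH^*(X)\cong\Jac(W)$ taking $c_1(X)$ to $W$. In particular, the eigenvalues of $c_1\star$, counted with multiplicity, are the critical values of $W$.
\end{conjecture}

One inclusion is well understood. Following Auroux \cite{Aur}, Yuan \cite{Yua} proved under a weak unobstructedness assumption that every critical value of the family Floer superpotential is an eigenvalue. He notes that his argument gives no converse. We prove both inclusions, and the ring isomorphism behind them, for the intrinsic mirror.

\begin{thm}
Conjecture \ref{conj} holds for the intrinsic mirror of a Fano pair with maximal boundary whenever that mirror is smooth. In general it holds over the smooth locus of the mirror.
\end{thm}

The precise statement is in \S\ref{ss:main}.

\subsubsection*{(1) What was known?}
The full conjecture has been verified in families where both sides can be computed, above all for toric manifolds \cite{FOOO}. The general results start from a Lagrangian brane and produce an eigenvalue or a factor of $QH^*(X)$; see \cite{She,San,AFOOO}. The closest to ours is due to Smith \cite{Smi}: an isolated critical point of the disk potential of a monotone torus contributes its local Jacobian ring as a factor. Such results do not bound the remaining factors. For that, one needs a mechanism that accounts for every quantum cohomology class.

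For normal crossings divisors, Borman--Sheridan--Varolgunes \cite{BSV} and Borman--El Alami--Sheridan \cite{BES} supply one. They exhibit $QH^*(X)$, as a module over the Novikov ring, as a deformation of $SH^*(X\setminus D)$. Pomerleano--Seidel \cite{PS} go further when $D$ is smooth. That this deformation should be the Jacobian ring of the mirror is the expectation described in \cite[\S1.2]{Smi}.

\subsubsection*{(2) Why the intrinsic mirror?}
A mirror built from smooth torus fibers can be too small for a converse. For example, the Gelfand--Cetlin torus of the quadric threefold misses the eigenvalue $0$ \cite{Smi,BP}. Gross--Hacking--Keel \cite{GHK} proposed that the ring of functions on the complete mirror is $SH^0(X\setminus D)$. Pomerleano \cite{Pom} proved that this ring is finitely generated, and we follow him in calling its spectrum the intrinsic mirror. It is expected to agree with the mirror of Gross--Siebert \cite{GS}; see \cite{Bud} for surfaces. We do not use this comparison.

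\subsection{Main result}\label{ss:main}
We work over $\C$. Let $X$ be a Fano manifold of dimension $n$, with a K\"ahler form $\omega$ in the class $c_1(X)$. We write $QH^*(X)$ for small quantum cohomology with the Novikov variable set to $1$. Let $D\in|-K_X|$, let $M=X\setminus D$, and let $\Omega$ be the holomorphic volume form on $M$ defined by $D$.

\begin{defn}\label{def:pair}
We call $(X,D)$ a \emph{Fano pair with maximal boundary} if, on a log resolution of $(X,D)$, the form $\Omega$ has at most simple poles and $n$ of its polar components have a common point.
\end{defn}

The first condition says that $(X,D)$ is log canonical. The divisor $D$ need not have normal crossings. Examples include toric Fano manifolds, del Pezzo surfaces with a nodal anticanonical curve, and flag varieties $G/P$ with the boundary of the open projected Richardson variety \cite{KLS}. For threefolds, compare \cite{ALP}.

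Grade the symplectic cohomology of $M$ by $\Omega$ and put
\[
R=SH^0(M),\qquad Y=\Spec R .
\]
This is a reduced affine scheme of finite type and pure dimension $n$ (Lemma \ref{lem:growth}). The superpotential $W\in R$ is the \emph{Borman--Sheridan class}, which counts Floer planes in $X$ meeting $D$ once; see \cite{Ton} and \S\ref{ss:W}. For a closed point $p$ of the smooth locus $Y^{\sm}$, let $\Jac_p(W)$ be the quotient of $\mathcal O_{Y,p}$ by the partial derivatives of $W$.

\begin{main}\label{thm:A}
Let $(X,D)$ be a Fano pair with maximal boundary. There is a unital algebra homomorphism
\[
\psi:R\to QH^{\mathrm{even}}(X),\qquad \psi(W)=c_1(X),
\]
with the following property. For every closed point $p\in Y^{\sm}$, it induces an isomorphism from $\Jac_p(W)$ to the localization $QH^*(X)_p$.
\end{main}

\begin{maincor}\label{cor:B}
The function $W$ has finitely many critical points on $Y^{\sm}$, and
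\[
QH^*(X)\cong\prod_{p\in Y^{\sm}}\Jac_p(W)\times\prod_{p\notin Y^{\sm}}QH^*(X)_p .
\]
On the factor indexed by $p$, the only eigenvalue of $c_1\star$ is $W(p)$. If $Y$ is smooth, then $H^{\mathrm{odd}}(X)=0$, $QH^*(X)\cong\Jac(W)$, and
\[
\det(T-c_1\star)=\prod_{dW(p)=0}\big(T-W(p)\big)^{\dim\Jac_p(W)} .
\]
\end{maincor}

The finiteness of the critical locus is part of the conclusion. The corollary also relates eigenvalues to disk counts. An exact graded Lagrangian torus $L$ in the Liouville domain of $M$ gives a morphism $H^1(L;\C^*)\to Y$, and $W$ pulls back to the disk potential of $L$ \cite{Ton}. So if $Y$ is smooth and covered by the images of such morphisms, every eigenvalue of $c_1\star$ is a critical value of a disk potential.

The theorem has two limits. It concerns the monotone symplectic form only. It also does not compute the factors at singular points of $Y$, beyond identifying their eigenvalues as values of $W$. These factors can be nonzero: by the theorem, they carry all of $H^{\mathrm{odd}}(X)$.

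\subsection{A homogeneity argument for degeneration}
We compute $QH^*(X)$ by a complex with differential $d=d_0+qd_1+q^2d_2+\cdots$, where $d_0$ computes $SH^*(M)$. Over $Y^{\sm}$, the terms $d_0$ and $d_1$ give the Koszul complex of $dW$. The higher terms might cancel a critical locus of large dimension, and they are not accessible by counting curves.

We remove them by evaluating the bracket with $W$ in two ways on a cochain $x$ with $dx=q^ry$. The geometry of the divisor identifies this bracket with $\partial_qd$, which gives $r\,q^{r-1}y$. The chain rule and the Euler identity for polyvector fields give $(2r-1)\,q^{r-1}y$. Hence $q^{r-1}y$ is trivial modulo $q^r$ unless $r=1$. The argument uses only operations on cohomology, and no $A_\infty$ or $L_\infty$ structure.

\subsection{Outline and major difficulties}

\medskip\noindent\textbf{(i)} \emph{We need $SH^*(M)$ in all degrees, without knowing $Y$.}

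In \S\ref{s:poly} we show that it is the algebra of polyvector fields over $Y^{\sm}$. Pascaleff \cite{Pas} studied this comparison for surfaces. We use the class $[\Omega]\in H^n(M)$, which defines an $n$-vector field on $Y$. Its behavior at infinity shows that it has no zeros on $Y^{\sm}$.

\medskip\noindent\textbf{(ii)} \emph{The divisor is singular, so Hamiltonians adapted to it do not exist on $X$.}

We follow the strategy of McLean \cite{McL20}, which combines control of Reeb orbits with the stable displaceability of $D$. In \S\ref{s:domain} we move a Liouville domain with controlled orbits from a log resolution into $X$, keeping it almost as large as $M$.

\medskip\noindent\textbf{(iii)} \emph{The deformation must remember the product and the class $c_1$.}

We construct it in \S\ref{s:floer}. Since $X$ is monotone, classical transversality suffices there. The degeneration argument and the proof of Theorem \ref{thm:A} are in \S\ref{s:proof}.

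\section{Preliminaries and reviews}

\subsection{The boundary}
Fix a projective log resolution $\widetilde X\to X$ which is an isomorphism over $M$. Write $\widetilde D=\widetilde X\setminus M=E_1\cup\dots\cup E_N$. After blowing up strata, we may assume that every nonempty $E_I=\bigcap_{i\in I}E_i$ is connected. There is an ample divisor $\sum\kappa_iE_i$ with positive integer coefficients.

Put $A_i=\operatorname{ord}_{E_i}\Omega+1\ge0$, and call $E_i$ \emph{essential} if $A_i=0$. Let $\Sigma$ be the simplicial complex of sets $I$ of essential indices with $E_I\neq\emptyset$. A face with $n$ elements is a \emph{corner}, and a face with $n-1$ elements is a \emph{wall}. Then
\begin{equation}\label{eq:pseudo}
\text{every face lies in a corner, and every wall lies in exactly two corners.}
\end{equation}
Indeed, $\Sigma$ is PL homeomorphic to the dual complex of a dlt modification of $(X,D)$ \cite{dFKX}, and the latter is equidimensional \cite{KX}. On a one-dimensional stratum of that model, the residue of $\Omega$ is a logarithmic form with a pole and no zeros, so it has exactly two poles.

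\subsection{Symplectic cohomology}
Symplectic cohomology is a BV algebra, with operator $\Delta$ of degree $-1$. In any BV algebra that vanishes in negative degrees, an element $f$ of degree zero gives the bracket operator
\[
\iota_f(x)=\Delta(fx)-f\Delta(x).
\]
It is a derivation of degree $-1$ and is linear over the degree zero part. It satisfies
\begin{equation}\label{eq:iota}
\iota_{fg}=f\iota_g+g\iota_f,\qquad \iota_f\iota_g=-\iota_g\iota_f .
\end{equation}

For $v\in\Z_{\ge0}^N$ with support $I$, let $S_I$ be the normal torus bundle over the open stratum of $E_I$, with $S_\emptyset=M$. Define
\[
H^*_{\log}=\bigoplus_v t^v H^*(S_{I}).
\]
The element $t^v\alpha$ has degree $|\alpha|+2\sum A_iv_i$ and weight $\sum\kappa_iv_i$. The product adds the vectors $v$ and multiplies the restrictions of the classes to the common stratum. The degree zero part $\bar R=H^0_{\log}$ is the Stanley--Reisner ring of $\Sigma$.

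\begin{thm}[Ganatra--Pomerleano, Pomerleano]\label{thm:GP}
The algebra $SH^*(M)$ has an exhaustive increasing filtration by weight, in which the image of $H^*(M)$ has weight zero. The associated spectral sequence is multiplicative, with first page $H^*_{\log}$. All of $\bar R$ survives, so that $\gr R=\bar R$.
\end{thm}

The spectral sequence is \cite[Theorem 1.1]{GP20}. The last assertion is \cite[Theorem 1.2]{Pom}, in the version for log nef pairs (all $A_i\ge0$) proved in \cite[\S4]{Pom}. In particular $SH^m(M)=0$ for $m<0$.

\begin{lem}\label{lem:BV}
The operator $\Delta$ preserves the filtration. On the first page it is given by $\Delta(t^v\alpha)=\pm t^v\,i_v\alpha$, where $i_v$ is contraction with the circle action of weights $v$ on $S_I$, and the sign depends only on $|\alpha|$.
\end{lem}

\begin{proof}
The argument is the usual one; compare \cite{GP21,Pas}. The Floer data for $\Delta$ can be chosen with arbitrarily small curvature, so $\Delta$ preserves the action filtration. The identification of the first page counts planes of low energy with contact order $v$ along $\widetilde D$ at a marked point. They are evaluated in $S_I$ by their leading normal jets in a fixed real tangent direction.

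Gluing on the rotating cylinder that defines $\Delta$ gives a circle of such planes with rotating output marker. After a rotation of the domain, the marker is fixed and the tangent direction turns once. This changes the evaluation by the circle action of weights $v$. The energies are unchanged, so the compactness argument of \cite[\S3]{GP20} applies to this family.
\end{proof}

\subsection{Relative symplectic cohomology}
For a nondegenerate Hamiltonian $H$ on $X$, let $CF^*(H)$ be the Floer complex over $\C[q^{\pm1}]$. The variable $q$ has degree $2$ and action $1$, and recapping by a sphere of Chern number $j$ is multiplication by $q^{\pm j}$. The differential increases action. We write $QH^*(X)[q^{\pm1}]$ for graded quantum cohomology.

Let $K\subset X$ be compact, and let $H_k$ increase to $0$ on $K$ and to $+\infty$ elsewhere. The group $SH^*_X(K)$ is the cohomology of the mapping telescope of the $CF^*(H_k)$, completed in each degree with respect to action \cite{Var21,BSV}.

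\begin{thm}[McLean, Varolgunes]\label{thm:full}
The divisor $D$ has a stably displaceable open neighborhood $U$. If $K$ is a compact domain with smooth boundary whose interior contains $X\setminus U$, then the PSS map $QH^*(X)[q^{\pm1}]\to SH^*_X(K)$ is an isomorphism.
\end{thm}

The first statement is \cite[Corollary 6.21]{McL20}. For the second, let $K'$ be the closed complement of a slightly smaller domain. Both $K'$ and $K\cap K'$ are stably displaceable, so their relative symplectic cohomology vanishes \cite{Var18}. The Mayer--Vietoris sequence \cite{Var21} for $X=K\cup K'$ gives the claim. See \cite{BSV} for these results in the graded form used here.

\section{Symplectic cohomology over the smooth locus}\label{s:poly}

We abbreviate $SH^*(M)$ to $SH^*$. A \emph{chart} is a principal open set $\Spec R_g\subset Y^{\sm}$ together with $z_1,\dots,z_n\in R$ that are \'etale coordinates on it. Every smooth point lies in a chart. We write $\iota_i=\iota_{z_i}$ and $\partial_i=\partial/\partial z_i$.

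\begin{prop}\label{prop:poly}
On every chart there are $\xi_1,\dots,\xi_n\in SH^1_g$ with $\iota_i\xi_j=\delta_{ij}$, and $SH^*_g$ is the exterior algebra over $R_g$ on these elements.
\end{prop}

\subsection{Growth}
The first part of the next lemma is also in \cite{Pom,HS}.

\begin{lem}\label{lem:growth}
The algebra $R$ is finitely generated, and each $SH^m$ is a finitely generated $R$-module. The scheme $Y$ is reduced of pure dimension $n$. For $m>n$, the support of $SH^m$ has dimension less than $n$.
\end{lem}

\begin{proof}
In a fixed degree, the non-essential coordinates of $v$ are bounded. If $i$ is essential and $v_i>0$, multiplication by $t_i$ identifies the summands indexed by $v$ and $v+e_i$. Hence $H^m_{\log}$ is finitely generated over $\bar R$. So is its subquotient $\gr SH^m$, and finite generation lifts to $R$ and $SH^m$.

By \eqref{eq:pseudo}, $\Spec\bar R$ is a reduced union of coordinate $n$-planes. So $R$ is reduced, and the part of weight at most $w$ in any nonzero ideal has dimension of order $w^n$. This excludes components of smaller dimension.

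Only vectors $v$ whose support is a corner contribute growth of order $w^n$ to $H^m_{\log}$. For a corner, $S_I$ is an $n$-torus. So for $m>n$, the part of weight at most $w$ in $SH^m$ has dimension $O(w^{n-1})$.
\end{proof}

\subsection{The bracket defined by the volume form}
Let $\mathbf a\in SH^n$ be the image of $[\Omega]\in H^n(M)$. For $f_j\in R$, put
\[
\{f_1,\dots,f_n\}=\iota_{f_1}\cdots\iota_{f_n}\mathbf a\in R .
\]
By \eqref{eq:iota}, this is alternating and a derivation in each argument. It therefore defines a section of $\bigwedge^nT_{Y^{\sm}}$.

\begin{lem}\label{lem:nonvanishing}
This section has no zeros on $Y^{\sm}$.
\end{lem}

\begin{proof}
\emph{Step 1: the leading term.} Since $\mathbf a$ has weight zero, the bracket preserves the filtration. It induces a bracket on $\bar R$, which can be computed in $H^*_{\log}$.

Let $I$ be a corner. If $v$ has support $I$, and $v'$ is zero or has support $I$, then Lemma \ref{lem:BV} gives $\iota_{t^v}(t^{v'}\alpha)=\pm t^{v+v'}i_v\alpha$. The period of $\Omega$ over the torus $S_I$ is a nonzero multiple of its residue, so it is nonzero. Hence, for $v_1,\dots,v_n$ with support $I$,
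\[
\{t^{v_1},\dots,t^{v_n}\}=c_I\det(v_1,\dots,v_n)\,t^{v_1+\dots+v_n},\qquad c_I\ne0 .
\]
In characteristic zero, derivations preserve minimal primes. So the bracket restricts to the component $\Spec\C[t_i:i\in I]$, where it must equal
\begin{equation}\label{eq:leading}
c_I\bigwedge_{i\in I}t_i\frac{\partial}{\partial t_i}.
\end{equation}
In particular the common zero set of all brackets in $Y$ has dimension less than $n$.

\emph{Step 2: a zero would reach a wall.} Suppose that the section has a zero on $Y^{\sm}$. It is a section of a line bundle, so its zero set has a component $P$ of dimension $n-1$.

Let $\mathcal Y$ be the spectrum of the Rees algebra of $R$, with parameter $h$. It is flat over $\C[h]$, its fiber at $h=0$ is $\Spec\bar R$, and it is $Y\times\C^*$ away from that fiber. The bracket extends $\C[h]$-linearly to $\mathcal Y$. All its values vanish on the closure $\mathcal P$ of $P\times\C^*$, which is a cone of dimension $n$.

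The intersection $\mathcal P\cap\{h=0\}$ is nonempty of pure dimension $n-1$. By \eqref{eq:leading}, it misses the open torus of every component. So it contains the coordinate plane of a wall, say $\{1,\dots,n-1\}$.

\emph{Step 3: the local model.} Choose a point of that plane where $t_1\cdots t_{n-1}\neq0$. By \eqref{eq:pseudo}, $\Spec\bar R$ has near this point the coordinates $t_1,\dots,t_{n-1},x,x'$ with the single relation $xx'=0$. Lift the $t_i$ to $\mathcal Y$. Let $S$ be the power series ring in $h$ and the $t_i$, centered at the point, with maximal ideal $\mathfrak m_S$. The completed local ring of $\mathcal Y$ is a flat deformation of a node over $S$. For suitable lifts of $x$ and $x'$, it is
\[
\mathcal O=S[[x,x']]/(xx'-\phi),\qquad \phi\in\mathfrak m_S .
\]

Consider the $S$-linear derivation $\xi=\{t_1,\dots,t_{n-1},\cdot\,\}$. Write, uniquely,
\[
\xi(x)=x\,p_1(x)+p_2(x'),\qquad \xi(x')=x'p_3(x')+p_4(x),
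\]
where the $p_j$ are power series over $S$. By \eqref{eq:leading}, $p_1(0)$ and $p_3(0)$ are units. In the equation $x'\xi(x)+x\xi(x')=0$, the terms with a positive power of $x'$ give
\[
x'p_2(x')=-\phi\,\big(p_3(x')-p_3(0)\big).
\]
So $p_2$ is a multiple of $\phi=xx'$, and $\xi(x)$ is a unit times $x$. Symmetrically, $\xi(x')$ is a unit times $x'$.

Thus $x$ and $x'$ vanish on the formal germ of $\mathcal P$. If $\phi\ne0$, the ring $\mathcal O/(x,x')=S/(\phi)$ has dimension $n-1$, which contradicts $\dim\mathcal P=n$. If $\phi=0$, then $\{x=x'=0\}$ lies in the locus where $\mathcal Y\to\Spec\C[h]$ is not smooth. This contradicts $P\subset Y^{\sm}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:poly}]
By Lemma \ref{lem:nonvanishing}, $\{z_1,\dots,z_n\}$ is a unit in $R_g$. Divide $\mathbf a$ by this unit and apply all the $\iota_i$ with $i\ne j$. Up to sign, this gives $\xi_j$ with $\iota_i\xi_j=\delta_{ij}$.

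The operators $\iota_i$ and the multiplications by $\xi_j$ satisfy the Clifford relations. Therefore
\[
SH^*_g=\textstyle\bigwedge(\xi_1,\dots,\xi_n)\otimes_\C Z^*,\qquad Z^*=\bigcap_i\ker\iota_i,\qquad Z^0=R_g .
\]
For $m>0$, multiplication by $\xi_1\cdots\xi_n$ embeds $Z^m$ in $SH^{n+m}_g$, so it suffices to show that the latter vanishes.

The bracket with $\xi_j$ acts on $SH^{n+m}_g$ and satisfies the Leibniz rule over $\pm\partial_j$. Hence the annihilator of this module is stable under every $\partial_j$. By Lemma \ref{lem:growth}, the annihilator is nonzero on each component of the chart. An ideal with these two properties is the unit ideal.
\end{proof}

\section{Large Liouville domains with controlled orbits}\label{s:domain}

For a function $\varphi$, put $\lambda_\varphi=\frac1{4\pi}d^c\varphi$, where $d^c=i(\bar\partial-\partial)$. Let $s$ be the section of $K_X^{-1}$ defining $D$. Choose the metric so that $\varphi=-\log|s|^2$ satisfies $\omega=d\lambda_\varphi$ on $M$. The \emph{mean degree} of a closed Reeb orbit is minus its mean Conley--Zehnder index with respect to $\Omega$.

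\begin{prop}\label{prop:domain}
Let $K_0\subset M$ be compact. There is a Liouville domain $(K,\lambda)$ in $(M,\omega)$ such that:
\begin{enumerate}
\item $K_0\subset\operatorname{int}K$, and $\lambda-\lambda_\varphi$ is exact on $K$;
\item $K$ is deformation equivalent, with its grading, to the standard domain of $M$;
\item every closed Reeb orbit of $\partial K$ has nonnegative mean degree.
\end{enumerate}
\end{prop}

We use two known facts about normal crossings divisors. Let $\omega_1$ be a K\"ahler form on $\widetilde X$ in a class $\sum k_i[E_i]$ with all $k_i>0$.

First, by \cite[Theorem 2.13]{MTZ}, there is a path $\omega_t=\omega_1+d\nu_t$, with $\nu_1=0$ and with $\nu_t$ supported arbitrarily close to $\widetilde D$. Each $\omega_t$ is symplectic on $\widetilde X$ and on every stratum, inducing the complex orientation, and $\omega_0$ is \emph{regularized}. The last condition means that there are compatible tubular neighborhoods, with radial functions $\rho_i$ and connection forms $\alpha_i$, in which $\omega_0$ is the pullback of a form on $E_I$ plus $\sum_{i\in I}d(\rho_i\alpha_i)$.

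Second, for a regularized form deformation equivalent to $\omega_1$ in this way, the primitive on $M$ can be changed by an exact form so that $M$ is exhausted by \emph{adapted} Liouville domains \cite[\S5]{McL12}, \cite[\S2]{GP20}. These are models of the standard domain. Their Reeb flows rotate the normal circles, with speeds depending on the $\rho_i$. Along a closed orbit with winding vector $v\ge0$, the linearized flow is the product of a circle action and a unipotent path. So its mean degree is $2\sum A_iv_i\ge0$.

It remains to embed a large adapted domain in $(M,\omega)$.

\begin{proof}[Proof of Proposition \ref{prop:domain}]
Fix a compact neighborhood $K_1\subset M$ of $K_0$. Let $\widetilde\varphi$ be a potential on $M$ for a K\"ahler form on $\widetilde X$ in the class $\sum\kappa_i[E_i]$. For $0<\delta'\ll\delta\ll1$, put
\[
\varphi'=(1-\delta)\varphi+\delta'\widetilde\varphi .
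\]
Then $\omega_1=d\lambda_{\varphi'}$ extends to a K\"ahler form on $\widetilde X$. Take the path $\omega_t$ above, with the $\nu_t$ supported away from $K_1$.

\emph{Step 1: inflation.} Near $E_i$, choose a path of sections $\zeta_{i,t}$ of the Hermitian line bundle $\mathcal O(E_i)$ and a path of unitary connections. The sections should vanish transversally on $E_i$ with the correct coorientation. Put
\[
\rho_i=|\zeta_{i,t}|^2,\qquad \alpha_i=\tfrac1{2\pi}\operatorname{Im}(\nabla\zeta_{i,t}/\zeta_{i,t}).
\]
We arrange that these come from the regularization at $t=0$, and from the holomorphic section and the Chern connection at $t=1$. This is possible because metrics and metric connections on an oriented plane bundle form a contractible space. The forms $d\alpha_i$ and $\sigma_i=d\rho_i\wedge\alpha_i$ extend smoothly over $E_i$. The form $\sigma_i$ is decomposable and coorients $E_i$.

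Let $\chi$ be nondecreasing, with $\chi(\rho)=\rho/\eta-1$ for $\rho\le\eta/2$ and $\chi(\rho)=0$ for $\rho\ge2\eta$. For small $\epsilon>0$, define
\[
\lambda'_t=\lambda_{\varphi'}+\nu_t+\epsilon(1+t)\sum_i\chi(\rho_i)\alpha_i,\qquad \omega'_t=d\lambda'_t .
\]
Then $\omega'_t$ extends to $\widetilde X$, and
\[
\omega'_t=\varpi+\sum_ic_i\sigma_i,\qquad \varpi=\omega_t+O(\epsilon),\qquad c_i=\epsilon(1+t)\chi'(\rho_i)\ge0 .
\]
Choose $\epsilon$ small, and then $\eta$ small. Since $\omega_t$ is positive on the strata, $\varpi^{n-|J|}\wedge\prod_{i\in J}\sigma_i$ is uniformly positive wherever $\rho_i\le2\eta$ for all $i\in J$. Expanding, and using $\sigma_i^2=0$, we get
\begin{equation}\label{eq:volumes}
(\omega'_t)^n\asymp\prod_k(1+c_k),\qquad \sigma_i\wedge(\omega'_t)^{n-1}\asymp\prod_{k\neq i}(1+c_k)\quad\text{where }\rho_i\le2\eta .
\end{equation}
The comparison is with a fixed volume form, and its constants do not depend on $\eta$. In particular $\omega'_t$ is symplectic.

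The form $\omega'_0$ is again regularized, after rescaling the radial functions. The form $\omega'_1$ is K\"ahler, and $\lambda'_1=\lambda_{\varphi_1}$. Here $\varphi_1-\varphi'$ vanishes on $K_1$ and has logarithmic poles along the $E_i$ with coefficients $2\epsilon$.

\emph{Step 2: from the regularized form to the K\"ahler form.} The function $g_i=\frac1{2\pi}\operatorname{Im}(\partial_t\zeta_{i,t}/\zeta_{i,t})$ is bounded, and $\partial_t\alpha_i-dg_i$ is smooth. So, after subtracting an exact form supported near $\widetilde D$, the derivative $\partial_t\lambda'_t$ becomes
\[
\theta_t=\epsilon\sum_i\chi(\rho_i)\alpha_i+(\text{a bounded form}).
\]
Define the Moser field $V_t$ on $M$ by $i_{V_t}\omega'_t=-\theta_t$. It vanishes on $K_1$. For any $1$-form $\xi$,
\[
\xi(V_t)\,(\omega'_t)^n=-n\,\xi\wedge\theta_t\wedge(\omega'_t)^{n-1}.
\]

At a given point let $I=\{i:\rho_i\le\eta/2\}$. For $i\in I$, the number $c_i=c=\epsilon(1+t)/\eta$ is as large as we wish. By \eqref{eq:volumes}, the term of $\theta_t$ with index $i$ contributes at least a constant times $\epsilon c^{-1}\rho_i^{-1}$ to $d\log\rho_i(V_t)$. Since $d\rho_i\wedge\sigma_i=0$ and $\alpha_j\wedge\sigma_j=0$, the term with index $j\in I\setminus\{i\}$ contributes only $O(\epsilon c^{-2}\rho_i^{-1/2}\rho_j^{-1/2})$. For large $c$, the diagonal terms absorb the others, and
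\[
\sum_{i\in I}d\log\rho_i(V_t)\ \ge\ C_1\sum_{i\in I}\rho_i^{-1}-C_2\sum_{i\in I}\rho_i^{-1/2},\qquad C_1>0 .
\]
The derivatives $\partial_t\log\rho_i$ are bounded. Extend each $\rho_i$ to a function that is positive away from $E_i$. Then $\sum_i\log\rho_i$ increases along the flow close to $\widetilde D$, so no trajectory reaches $\widetilde D$. The time-one map is an exact embedding $(M,\lambda'_0)\to(M,\lambda_{\varphi_1})$ that fixes $K_1$.

\emph{Step 3: from $\widetilde X$ to $X$.} The function $\varphi$ has a logarithmic pole along every $E_i$. So if $\delta'$ and $\epsilon$ are small compared with $\delta$, then $g=\varphi-\varphi_1$ is proper and bounded below on $M$. The potentials $\varphi_1+tg$ are strictly plurisubharmonic. Their Moser field is a positive multiple of $-\nabla g$, so its forward flow exists for all time. This gives an exact embedding $(M,\lambda_{\varphi_1})\to(M,\lambda_\varphi)$.

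On $K_1$, the function $g$ is $C^2$-small when $\delta$ is small. Hence the image of $\operatorname{int}K_1$ contains $K_0$. Take an adapted domain for $\omega'_0$ containing $K_1$, and let $K$ be its image under the two embeddings. Both embeddings come from isotopies along paths of symplectic forms, so they respect the gradings.
\end{proof}

\section{Deforming symplectic cohomology to quantum cohomology}\label{s:floer}

Fix $K$ as in Proposition \ref{prop:domain}, with $K_0=X\setminus U$ and $U$ as in Theorem \ref{thm:full}. Let $K^+\subset M$ be the union of $K$ and a collar $1\le\tau\le\tau_+$, where $\tau$ is the Liouville coordinate.

Perturb $s$ outside a neighborhood of $K^+$ to a transverse smooth section. Its zero set $Z$ is a submanifold dual to $c_1(X)$. For a compact surface $u$ with boundary in $K^+$,
\begin{equation}\label{eq:intersection}
u\cdot Z=u\cdot D=\int u^*\omega-\int_{\partial u}\lambda .
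\end{equation}
This number is also the first Chern number of $u$ relative to $\Omega$.

\subsection{The filtration}
Choose a Morse function $G\ge0$ on $X\setminus\operatorname{int}K^+$ that equals $\tau-\tau_+$ near $\partial K^+$. Choose nondegenerate Hamiltonians $H_k$ increasing to $0$ on $K$ and to $+\infty$ elsewhere, of the following shape:
\begin{itemize}
\item on $K$, they are negative and $C^2$-small;
\item on the collar, they are small perturbations of functions of $\tau$;
\item near $X\setminus\operatorname{int}K^+$, they equal $h_k+\varepsilon G$, with constants $h_k\to\infty$ and a small $\varepsilon>0$.
\end{itemize}

An orbit $x$ in $K^+$ determines a generator of $CF^*(H_k)$ whose degree is given by $\Omega$ and whose action is $\int H_k\,dt-\int x^*\lambda$. By \eqref{eq:intersection}, a curve $u$ joining such orbits is counted with weight $q^{u\cdot D}$. The degree of an orbit differs from its mean degree by a bounded amount. So by Proposition \ref{prop:domain}(3) there is a constant $C$, independent of $k$, such that
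\begin{equation}\label{eq:lower}
|x|\ge-C\quad\text{for every orbit $x$ in $K^+$.}
\end{equation}

Let $CF^{(a,b)}(H_k)$ be the subquotient complex of generators with action in $(a,b)$, for generic $a<b$. The orbits outside $K^+$ are constant, and in a fixed degree their actions are $h_k+O(1)$. So, in any finite range of degrees and for large $k$, this complex involves only orbits in $K^+$.

We use the standard operations on the closed monotone manifold $X$. These are the differential, continuation maps, the pair-of-pants product, $\Delta$, the PSS map, and the homotopies among them. Each may be followed by continuation to a larger $H_k$.

We choose the Floer data to be monotone, so that the operations do not decrease action; the PSS map decreases it by a bounded amount. The almost complex structures are of contact type near $\partial K^+$ and generic elsewhere. Near $X\setminus\operatorname{int}K^+$, the Hamiltonian term is $G\vartheta$ plus a $1$-form on the domain, where $\vartheta$ is a $1$-form on the domain with $d\vartheta\le0$. This requires the value of $\varepsilon$ at the output to be at least the sum of its values at the inputs. By Lemma \ref{lem:stable} below, this is no restriction.

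\begin{lem}\label{lem:positive}
Let $u$ be a solution for such data, with all asymptotics in $K^+$. Then either $u$ lies in $K^+$, or $u\cdot D\ge1$.
\end{lem}

\begin{proof}
Let $\Sigma'$ be the part of the domain mapping outside $\operatorname{int}K^+$. Moving the hypersurface slightly if necessary, we may assume it is a compact surface with boundary. If $u$ leaves $K^+$, its energy on $\Sigma'$ is positive. Since $G\,d\vartheta\le0$, and $G=0$ on the boundary, \eqref{eq:intersection} gives
\[
0<E(u|_{\Sigma'})\le\int_{\Sigma'}u^*\omega=u\cdot D+\int_{\partial\Sigma'}u^*\lambda .
\]
The last integral equals $\int_{\partial\Sigma'}\lambda(du-X_G\otimes\vartheta)+\tau_+\int_{\Sigma'}d\vartheta$. The first term is nonpositive by the contact type condition, as in \cite[Lemma 7.2]{AS}. The second is nonpositive by assumption.
\end{proof}

Let $F^j$ be the span of the generators $q^ix$ with $i\ge j$. By the lemma, the differential has the form $d=d_0+qd_1+\cdots$, and all the operations respect this filtration. Their terms of order zero count curves in $K^+$. For $-\infty\le j<j'\le\infty$, put
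\[
\mathcal H^{(a,b)}(j,j')=\varinjlim_kH^*\big((F^j/F^{j'})\,CF^{(a,b)}(H_k)\big).
\]

\begin{lem}\label{lem:stable}
For finite $j$, we have $\mathcal H^{(a,b)}(j,j+1)=q^jSH^{(a-j,b-j)}(K)$, where the right side is action-truncated symplectic cohomology. The groups $\mathcal H^{(a,b)}(j,j')$ do not depend on $\varepsilon$. In a fixed degree, they do not depend on $b$ once $b$ exceeds a bound depending only on that degree.
\end{lem}

\begin{proof}
The complex $F^j/F^{j+1}$ is a truncated Floer complex of $H_k|_{K^+}$ in the completion of $K$. Extend $H_k|_{K^+}$ to the completion by bending it up to a generic slope close to $h_k/(2\tau_+)$ just beyond $\tau_+$. The new orbits have action at least $h_k/3$, so for large $k$ they do not enter the window. The extended Hamiltonians are cofinal among those that are negative on $K$ and linear at infinity. They therefore compute truncated symplectic cohomology, as in \cite[Lemma 5.1]{CO}. This proves the first statement.

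By \eqref{eq:lower}, $F^j$ vanishes in degree $m$ when $2j>m+C$. The filtration is also exhaustive. So vanishing and isomorphism statements can be checked on the graded pieces. A continuation map that increases $\varepsilon$ is an isomorphism on these pieces, which gives the second statement.

Finally, let $b'>b>(m+C)/2$. Every graded piece of $\mathcal H^{(b,b')}$ vanishes in degree $m$. Indeed, either $j\ge b$ and there are no generators, or $j<b$ and the window $(b-j,b'-j)$ is positive, where $SH(K)$ vanishes. The long exact sequence for $a<b<b'$ gives the last statement.
\end{proof}

For $1\le r\le\infty$ and $b$ in the stable range, define
\[
B_r=\varinjlim_{a\to-\infty}\mathcal H^{(a,b)}(0,r).
\]
The product takes windows $(a,b)$ and $(a',b)$ to the window $(a+a',\,b+\min(a,a'))$. For given $a$ and $a'$, we can take $b$ so large that the output is in the stable range. Hence the product is defined on $B_r$, and so is $\Delta$. The usual homotopies respect the filtration, so $B_r$ is a BV algebra over $\C[q]$.

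\begin{prop}\label{prop:B}
\leavevmode
\begin{enumerate}
\item $B_1=SH^*(M)$ as BV algebras.
\item For all $r$, the algebra $B_r$ vanishes in negative degrees, and reduction modulo $q$ identifies $B_r^0$ with $R$.
\item The PSS map is a ring isomorphism $QH^*(X)[q^{\pm1}]\to B_\infty[q^{-1}]$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) follows from Lemmas \ref{lem:positive} and \ref{lem:stable} and Proposition \ref{prop:domain}(2).

For (2), use the exact sequence
\[
\cdots\to B_{r-1}^{m-2}\xrightarrow{\ q\ }B_r^m\to B_1^m\to B_{r-1}^{m-1}\to\cdots,
\]
where $r-1=\infty$ if $r=\infty$. By \eqref{eq:lower}, all these groups vanish in degrees below $-C$. Since $B_1$ vanishes in negative degrees, induction on $m$ shows the same for every $B_r$. The case $m=0$ of the sequence then gives $B_r^0=R$.

For (3), the filtration is exhaustive, so $B_\infty[q^{-1}]$ is the cohomology of the telescope modulo generators of action greater than $b$. In each degree this is independent of large $b$. By the Milnor sequence it is $SH^*_X(K)$, and Theorem \ref{thm:full} shows that the PSS map is bijective. It is multiplicative because it takes the quantum product to the pair-of-pants product \cite{PSS}, and this is compatible with truncation.
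\end{proof}

\subsection{The superpotential}\label{ss:W}
Let $\Theta$ be the PSS cocycle of $Z$. It has degree $2$ and counts Floer planes whose marked point lies on $Z$. Such planes leave $K^+$, so $\Theta\in F^1$ by Lemma \ref{lem:positive}. Define
\[
W=[q^{-1}\Theta]\in B^0_\infty=R .
\]
Its reduction modulo $q$ counts the planes with $u\cdot D=1$, so it is the Borman--Sheridan class. Let $\psi$ be the composite
\[
R=B^0_\infty\to B_\infty[q^{-1}]^0\cong QH^{\mathrm{even}}(X),
\]
where the last identification is Proposition \ref{prop:B}(3) with $q=1$. It is a unital algebra homomorphism, and $\psi(W)=c_1(X)$.

The next identity is a filtered form of the Cartan homotopy formula; compare Seidel \cite{Sei}. We fix the overall sign of $\Delta$ so that it holds as written.

\begin{prop}\label{prop:cartan}
Let $r$ be finite, and let $x\in F^0$ be a cochain with $dx=q^ry$, where $y\in F^0$. Then
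\[
\iota_W[x]=r\,[q^{r-1}y]\quad\text{in }B_r .
\]
\end{prop}

\begin{proof}
Let $c_Z$ count Floer cylinders with $u(0,0)\in Z$. Gluing the planes that define $\Theta$ into the pair of pants shows that multiplication by $\Theta$ is homotopic to $c_Z$.

The operator $\Delta$ counts cylinders whose two asymptotic markers differ by an angle $\phi\in[0,1]$. Add a marked point, constrained to $Z$, on a path that joins the two markers and turns through the angle $\phi$. When the point escapes to either end, we get $\Delta c_Z$ and $c_Z\Delta$. The paths for $\phi=0$ and $\phi=1$ differ by one turn around the cylinder. So $\Delta c_Z-c_Z\Delta$ is homotopic to the count of Floer cylinders with a marked point on $\{0\}\times S^1$ that maps to $Z$.

For translation invariant data, this counts each rigid trajectory $u$ with multiplicity $u\cdot Z$. By \eqref{eq:intersection}, it is the operator $\sum_jj\,q^jd_j=q\,\partial_qd$.

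Every curve in these homotopies meets $Z$. By Lemma \ref{lem:positive}, the homotopies map $F^j$ to $F^{j+1}$, so we may divide them by $q$. Thus $\iota_W$ acts on $B_r$ as $\partial_qd$. Finally,
\[
(\partial_qd)x=\partial_q(dx)-d(\partial_qx)=rq^{r-1}y+q^r\partial_qy-d(\partial_qx),
\]
and both $\partial_qx$ and $\partial_qy$ lie in $F^0$. The operator $\partial_q$ lowers the action window by one, which is harmless in the stable range.
\end{proof}

\section{Degeneration and the proof of the main result}\label{s:proof}

\subsection{The higher differentials vanish over the smooth locus}
Fix a finite $r\ge1$. Write $x\mapsto\bar x$ for the reduction $B_r\to B_1$, and define
\begin{align*}
\mu&:B_1\to B_r, &[x]&\mapsto[q^{r-1}x],\\
\beta_r&:B_r\to B_1, &[x]&\mapsto[q^{-r}dx],\\
\gamma&:B_1\to B_r, &[x]&\mapsto[q^{-1}dx].
\end{align*}
These maps are $R$-linear, because $R=B_\infty^0$. For $x\in B_r$, $\xi\in B_1^1$ and $f\in R$, they satisfy
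\begin{align}
\gamma(\bar x)&=\mu\beta_r(x),\label{eq:r1}\\
\gamma(\xi\bar x)&=\gamma(\xi)\,x-\mu\big(\xi\,\beta_r(x)\big),\label{eq:r2}\\
\beta_r\iota_f&=-\iota_f\beta_r,\label{eq:r3}\\
\iota_W&=r\,\mu\beta_r\quad\text{on }B_r .\label{eq:r4}
\end{align}
The first is immediate from the definitions. The second is the Leibniz rule for $d$, applied to the product of cochain representatives and divided by $q$. The third holds because $\Delta$ anticommutes with $d$ and $f$ is represented by a cocycle in $F^0$. The fourth is Proposition \ref{prop:cartan}. For $r=1$, it says that $\beta_1=\iota_W$.

\begin{prop}\label{prop:degenerate}
After localization to a chart, $\im\beta_r\subset\im\beta_{r-1}$ for every $r\ge2$.
\end{prop}

\begin{proof}
Localize all groups at $g$, and take $\xi_1,\dots,\xi_n$ from Proposition \ref{prop:poly}. That proposition gives the Euler identity
\begin{equation}\label{eq:euler}
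\sum_i\xi_i\,\iota_i=m\quad\text{on }SH^m_g .
\end{equation}
By \eqref{eq:iota}, the map $f\mapsto\iota_fx$ is a derivation from $R$ to $(B_r)_g$, for each $x$. So the chain rule $\iota_W=\sum_i(\partial_iW)\,\iota_i$ holds on $(B_r)_g$.

The element $\gamma(\xi_i)$ has degree zero, and its reduction is $\beta_1\xi_i=\iota_W\xi_i=\partial_iW$. By Proposition \ref{prop:B}(2), $\gamma(\xi_i)=\partial_iW$.

Let $x\in(B_r)_g$ have degree $m$, and put $y=\beta_r(x)$. Then $y$ has degree $m+1-2r$. Apply \eqref{eq:r2} to $\xi_i$ and $\iota_ix$, and then use \eqref{eq:r3}, \eqref{eq:euler} and \eqref{eq:r1}:
\begin{align*}
\iota_Wx=\sum_i\gamma(\xi_i)\,\iota_ix
&=\gamma\Big(\sum_i\xi_i\,\iota_i\bar x\Big)-\mu\Big(\sum_i\xi_i\,\iota_iy\Big)\\
&=m\,\mu(y)-(m+1-2r)\,\mu(y)\\
&=(2r-1)\,\mu(y).
\end{align*}
On the other hand, $\iota_Wx=r\mu(y)$ by \eqref{eq:r4}. Hence $(r-1)\mu(y)=0$, and so $\mu(y)=0$. The sequence
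\[
B_{r-1}\xrightarrow{\ \beta_{r-1}\ }B_1\xrightarrow{\ \mu\ }B_r
\]
is exact, so $y\in\im\beta_{r-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
The filtration $F^j$ gives a spectral sequence of $R$-modules with
\[
E_1=SH^*(M)[q^{\pm1}].
\]
Its $r$-th differential is induced by $q^r\beta_r$, and its boundaries up to that stage are the image of $\beta_r$. In each degree the filtration is exhaustive and vanishes for large $j$. So the spectral sequence converges, and by Proposition \ref{prop:B}(3) its limit is $QH^*(X)[q^{\pm1}]$. The edge map on $R\subset E_1$ is $\psi$.

Localize to a chart, which is an exact operation. By Proposition \ref{prop:poly} and the identity $\beta_1=\iota_W$, the first page is the Koszul complex of $\partial_1W,\dots,\partial_nW$ over $R_g$, with $q^{\pm1}$ adjoined. By Proposition \ref{prop:degenerate}, all later differentials vanish. So the Koszul cohomology is the associated graded of $QH^*(X)_g$.

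This space has finite dimension. In particular its degree zero part
\[
R_g/(\partial_1W,\dots,\partial_nW)
\]
has finite dimension. Since $R_g$ is regular of pure dimension $n$, the $\partial_iW$ form a regular sequence at each of their common zeros. Hence the Koszul cohomology vanishes in positive degrees.

It follows that the edge map $\psi:R_g\to QH^*(X)_g$ is surjective, and that its kernel is the Jacobian ideal. Localizing at a point of the chart gives the theorem. The identity $\psi(W)=c_1(X)$ was shown in \S\ref{ss:W}. \qed

\subsection{Proof of Corollary \ref{cor:B}}
The image of $\psi$ is a central subalgebra of finite dimension. So $QH^*(X)$ is the product of its localizations at finitely many closed points of $Y$. On the factor at $p$, the element $c_1-W(p)=\psi(W-W(p))$ is nilpotent. By Theorem \ref{thm:A}, the factor at a smooth point is $\Jac_p(W)$. It is concentrated in even degree, and it is nonzero exactly when $dW(p)=0$. All the assertions follow. \qed

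\begin{rmk}
The singular points that contribute are constrained as well. The map $\psi$ kills $\im\beta_1\cap R=\iota_W(SH^1)$. So if $QH^*(X)_p\ne0$, then $\iota_W\xi$ vanishes at $p$ for every $\xi\in SH^1(M)$. In this sense, every eigenvalue of $c_1\star$ is a value of $W$ at a point where it is stationary along all the vector fields supplied by symplectic cohomology.
\end{rmk}

\end{document}
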